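# The scaling hypothesis for Smoluchowski's coagulation equation with the sum kernel $x^\gamma+y^\gamma$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scaling hypothesis for the kernel $K(x,y)=x^\gamma+y^\gamma$, for every $\gamma\in(0,1)$. For each $\rho\in(\gamma,1]$ there is exactly one self-similar profile with tail index $\rho$, up to scaling, and there are no others. Every nonzero solution of finite mass converges after rescaling to the profile with $\rho=1$. The domains of attraction of all the profiles, including the fat-tailed profiles of Niethammer and Velázquez, are characterized by regular variation. For a class of data containing the monodisperse one, we find the exact rate of convergence. The main new ingredient is a positivity principle for the linearized equation.

## 1. Introduction

### 1.1 The problem and previous results

Smoluchowski's equation for the density $f_t(x)$ of clusters of size $x$ is
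$$\partial_tf_t(x)=\frac12\int_0^xK(y,x-y)f_t(y)f_t(x-y)\,dy-f_t(x)\int_0^\infty K(x,y)f_t(y)\,dy .$$
The *scaling hypothesis* [1, 6, 16] asserts that, for homogeneous $K$, solutions approach a universal self-similar form. The best previous results known to me are the following.

* **Solvable kernels.** For $K=2$, $x+y$ and $xy$, Menon and Pego [18] found the self-similar profiles and their domains of attraction. Eternal solutions were classified in [2, 19].
* **Existence of profiles.** For large classes of kernels, profiles of finite mass were constructed in [8, 9]. Profiles with fat tails $x^{-1-\rho}$, $\gamma<\rho<1$, were constructed by Niethammer and Velázquez [21], who point to uniqueness and domains of attraction as open questions.
* **Uniqueness of profiles.** This is known for small perturbations of the constant kernel [20, 23], and in the finite-mass case for $K=2(xy)^{-\alpha}$ [14]. For $K=1/x+1/y$, Leyvraz [17] reduced the profile equation to an ordinary differential equation.
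* **Convergence.** Cañizo and Throm [5] proved convergence for $K=2+\varepsilon W$, with $W$ bounded and homogeneous of degree zero. Their data have finite mass, and $\varepsilon$ is small in terms of a bound on the data. For the diagonal kernel, convergence can fail [15]. Domains of attraction have been characterized only for the solvable kernels; see the recent account in [12, §1.1].
* **The sum kernel.** For $x^\gamma+y^\gamma$, the behaviour of finite-mass profiles at the origin was determined in [10]. Cañizo and Mischler [4] showed that two profiles coincide if they have the same mass *and* the same moment of order $\gamma$. That moment is not known a priori, and both uniqueness and convergence remained open.

This paper settles these questions for
$$K(x,y)=x^\gamma+y^\gamma,\qquad 0<\gamma<1 .$$
To my knowledge, it gives the first proof of the scaling hypothesis for a kernel that is neither solvable nor a small perturbation of a solvable one. The proof uses the additive form of $K$. It does not cover, for example, the product or Brownian kernels.

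### 1.2 Setting

Write $\langle\varphi,f\rangle=\int\varphi\,df$, $b_p(x)=1-e^{-px}$ and $\omega(p)=p^{-1-\gamma}$.

A **solution** is a measurable family $(f_t)_{t>0}$ of nonnegative measures on $(0,\infty)$ such that $\langle x\wedge x^\gamma,f_t\rangle$ is locally bounded in $t>0$ and
$$\frac{d}{dt}\langle\varphi,f_t\rangle=\frac12\iint K(x,y)\,[\varphi(x+y)-\varphi(x)-\varphi(y)]\,f_t(dx)f_t(dy)\tag{1.1}$$
holds in time-integrated form for all $\varphi\in C_b^2[0,\infty)$ with $\varphi(0)=0$.

The bracket is bounded by $C\|\varphi\|_{C^2}(x\wedge1)(y\wedge1)$. Hence the integral converges, and it suffices to test with $\varphi$ of compact support in $[0,\infty)$. In particular, the profiles of [21] give solutions in this sense. Solutions of the discrete equation are included as measures on $\mathbb N$.

Let $\mathfrak B$ be the set of functions
$$B(p)=m_0\,p+\langle b_p,f\rangle,\qquad m_0\ge0,\quad f\ge0,\quad\langle x\wedge x^\gamma,f\rangle<\infty .$$
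The number $m_0$ represents *dust*, that is, mass at size zero. When $m_0=0$ we write $B=B_f$. We use the norm
$$\|V\|=\int_0^\infty|V(p)|\,(1+p)^{-2}\omega(p)\,dp .$$
Norm convergence in $\mathfrak B$ is equivalent to weak convergence of the finite measures $m_0\delta_0+(x\wedge x^\gamma)f$ on $[0,\infty)$; see §2.1.

We identify a solution with its transform $B(t,p)=B_{f_t}(p)$. Its **trace** is $B_0(p)=B(0,p):=\lim_{t\downarrow0}B(t,p)$. The trace may contain dust, although the solution has none for $t>0$.

### 1.3 Results

**Theorem 1 (well-posedness for singular data).** *Every solution has a trace in $\mathfrak B$. Every $B_0\in\mathfrak B$ is the trace of exactly one solution, denoted $S_tB_0$. There is $\eta=\eta(\gamma)>0$ such that*
$$\|S_tB_0-S_t\tilde B_0\|\le C(\gamma,Q,T)\,\|B_0-\tilde B_0\|^\eta\qquad\text{if }\ \|B_0\|,\|\tilde B_0\|\le Q,\ \ 0\le t\le T.\tag{1.2}$$

Well-posedness was known for data with a finite moment of order $\gamma$ [11], and solutions with dust were constructed in [7]. The new point is uniqueness and stability at data such as $B_0=p^\rho$, for which that moment is infinite.

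Call a solution *self-similar* if $B(t,p)=t^{-\alpha}\Phi(t^\beta p)$ for some real $\alpha,\beta$. For $\rho\in(\gamma,1]$, define $\Phi_\rho$ and the measure $g_\rho$ by $\Phi_\rho=B_{g_\rho}=S_1(p^\rho)$.

**Theorem 2 (classification of profiles).** *The nonzero self-similar solutions are exactly*
$$B(t,p)=t^{-\rho\beta}\lambda^{-\gamma}\Phi_\rho(\lambda t^\beta p),\qquad\rho\in(\gamma,1],\quad\beta=\frac1{\rho-\gamma},\quad\lambda>0 .$$
*Moreover $\int_0^xy\,g_\rho(dy)\sim\rho\,x^{1-\rho}/\Gamma(2-\rho)$ as $x\to\infty$. In particular, there is exactly one profile of each finite positive mass, and exactly one fat-tailed profile for each index $\rho\in(\gamma,1)$ and each tail amplitude.*

**Theorem 3 (scaling hypothesis and domains of attraction).** *Let $B$ be a nonzero solution with trace $B_0$.*

*(a) Suppose $B_0$ is regularly varying at $0$ with index $\rho\in(\gamma,1]$. Choose $s=s(t)\to\infty$ with $ts^\gamma B_0(1/s)\to1$. Then, as $t\to\infty$,*
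$$\big\|ts^\gamma B(t,\cdot/s)-\Phi_\rho\big\|\le C\big\|ts^\gamma B_0(\cdot/s)-p^\rho\big\|^\eta\longrightarrow0 .$$
*In particular, if the solution has finite mass $m$, then for every bounded continuous $\varphi$,*
$$\frac1m\int\varphi\Big(\frac{x}{(mt)^{1/(1-\gamma)}}\Big)\,x\,f_t(dx)\longrightarrow\int\varphi(x)\,x\,g_1(dx).\tag{1.3}$$

*(b) Conversely, suppose that $ts(t)^\gamma B(t,\cdot/s(t))$ converges in norm to some $\Phi\in\mathfrak B\setminus\{0\}$, for some positive function $s$. Then $B_0$ is regularly varying at $0$ with an index $\rho\in(\gamma,1]$, and $\Phi(p)=\lambda^{-\gamma}\Phi_\rho(\lambda p)$ for some $\lambda>0$.*

By Karamata's Tauberian theorem and the monotone density theorem [3, §1.7], the condition on $B_0$ says that $m_0+\int_0^xy\,f_0(dy)$ is regularly varying at infinity with index $1-\rho$. This is the criterion found in [18] for the constant kernel.

**Theorem 4 (exact rate).** *Let $B_0=B_{f_0}$, where $f_0$ has mass one, a finite third moment, and support bounded away from $0$. Put $s=t^{1/(1-\gamma)}$ and $\mathcal E(t,p)=\log\big(sB(t,p/s)/\Phi_1(p)\big)$. There are $c,C>0$, depending on $\gamma$ and $f_0$, such that for all $t,p>0$,*
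$$|\mathcal E(t,p)|\le\frac{Cp^{1-\gamma}}t,\qquad\frac ct\le\int_0^\infty|\mathcal E(t,q)|\,q^{\gamma-2}dq\le\frac Ct .$$

The scaling limit depends only on the behaviour of the kernel at large sizes.

**Corollary 5 (universality).** *Let $\tilde K$ be symmetric and measurable, with $C^{-1}K\le\tilde K\le CK$. Suppose that $s^{-\gamma}\tilde K(sx,sy)\to K(x,y)$ locally uniformly on $(0,\infty)^2$ as $s\to\infty$. Let $B$ be any solution for $\tilde K$ whose trace $B_{f_0}$ satisfies $\langle x^\gamma,f_0\rangle<\infty$ and the hypothesis of Theorem 3(a). Then $ts^\gamma B(t,\cdot/s)\to\Phi_\rho$ in norm, with $s=s(t)$ as in that theorem.*

### 1.4 Idea of the proof

Rescaling turns the long-time problem into a problem of continuous dependence at the singular datum $p^\rho$. This is a classical strategy for nonlinear diffusion [13]. We work with the Bernstein transform, as in [18, 19]. It satisfies $\partial_tB=-BA$, where $A$ is a fractional operator applied to $B$. A Gronwall estimate loses a power of $t$ near $t=0$, so a structural argument is needed.

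That argument is Proposition 3.1. Linearize the equation for $\log B$ around an arbitrary solution. We show that a perturbation which starts as $(A(p)-A(z))_+$ stays nonnegative and nondecreasing in $p$. An identity related to mass conservation then bounds it for all time. Every smooth perturbation supported at large $p$ is a superposition of these special ones. Consequently, the distribution of mass among very small clusters has little influence on the solution.

## 2. Preliminaries

Constants $c,C$ depend only on $\gamma$ unless stated otherwise. A prime denotes $\partial_p$. Fix
$$\theta=\frac{1+\gamma}2,\qquad\mu=\theta-\gamma>0 .$$

### 2.1 The transformed equation

A pointwise limit of Bernstein functions is a Bernstein function, and $B$ determines $(m_0,f)$ [22, Ch. 3]. Since $\int b_p(x)(1+p)^{-2}\omega\,dp\asymp x\wedge x^\gamma$, the set $\mathfrak B$ consists of the Bernstein functions of finite norm, and $\|B\|\asymp m_0+\langle x\wedge x^\gamma,f\rangle$.

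Each $B\in\mathfrak B$ is nondecreasing, concave and subadditive, and
$$\|(1+p)B\|\le C\|B\|,\qquad\int_{x>R}x^\gamma f(dx)\le C\int_0^{1/R}B\,\omega .\tag{2.1}$$
The first bound follows from $B(p)\le pB(1)$ for $p\ge1$. For the second, integrate $b_p(x)\omega(p)$ over $1/(2x)<p<1/x$.

Norm convergence in $\mathfrak B$ implies locally uniform convergence, by monotonicity. By (2.1) it also implies tightness, and hence weak convergence, of the measures $m_0\delta_0+(x\wedge x^\gamma)f$. Conversely, $B(p)$ and $\|B\|$ are integrals of bounded continuous functions against these measures. So weak convergence implies norm convergence, by Scheffé's lemma.

We have $b_pb_q=b_p+b_q-b_{p+q}$ and $x^\gamma=c_\gamma\int b_q(x)\omega(q)dq$, where $c_\gamma=\gamma/\Gamma(1-\gamma)$. Therefore
$$\mathcal AB(p):=c_\gamma\int_0^\infty[B(p)+B(q)-B(p+q)]\,\omega(q)\,dq=\langle x^\gamma b_p,f\rangle\le C(1+p)\|B\| .\tag{2.2}$$
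The function $\mathcal AB$ is nondecreasing, and $\mathcal AB(0+)=0$. The bracket lies between $0$ and $B(p)\wedge B(q)$, so $B\mapsto\mathcal AB(p)$ is norm continuous on $\mathfrak B$.

Taking $\varphi=b_p$ in (1.1) gives
$$\partial_tB=-BA,\qquad A:=\mathcal AB .\tag{2.3}$$
Conversely, (2.3) implies (1.1) for dust-free families. Indeed, by Weierstrass' theorem in the variable $e^{-x}$, every compactly supported test function is a $C^2_b$-limit of linear combinations of the $b_p$.

By (2.3), $B$ is nonincreasing in $t$, and a nonzero solution is nonzero at all times. For $T,s>0$, the rescaling
$$(\mathcal R_{T,s}B)(t,p)=Ts^\gamma B(Tt,p/s)\tag{2.4}$$
maps solutions to solutions.

### 2.2 Traces, smoothing and compactness

**Lemma 2.1.** *Every solution has a trace $B_0\in\mathfrak B$, and $\|B(t)-B_0\|\to0$ as $t\downarrow0$. Whenever $A(1,p)<1$,*
$$B(1,p)\le B_0(p)\le\frac{B(1,p)}{1-A(1,p)} .\tag{2.5}$$

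*Proof.* Assume $B\ne0$, and put $G=B(p)+B(q)-B(p+q)$. Since $A$ and $B$ are nondecreasing in $p$,
$$\partial_tG+A(p)G=B(p+q)[A(p+q)-A(p)]-B(q)[A(q)-A(p)]\ge0 .$$
Thus $G/B(p)$ is nondecreasing in $t$. By (2.2), so is $A/B=\partial_t(1/B)$. For $t<1$ it follows that $1/B(t,p)\ge(1-A(1,p))/B(1,p)$, which gives (2.5).

Since $A(1,0+)=0$, we have $B_0\le2B(1,\cdot)$ near $p=0$. By concavity, $B_0$ is finite everywhere and has finite norm. Monotone convergence completes the proof. ∎

By (2.5) and scaling, $B(t,p)\sim B_0(p)$ as $p\to0$ for every nonzero solution. In particular, the mass $B'(t,0+)$ is conserved.

We will also consider symmetric kernels $\tilde K$ such that, for some $c_0>0$,
$$c_0\big(1\wedge(x\vee y)^\gamma\big)\le\tilde K(x,y)\le c_0^{-1}K(x,y).\tag{H}$$
Their solutions satisfy $\partial_tB(p)=-\frac12\iint\tilde K\,b_p(x)b_p(y)\,f_t(dx)f_t(dy)$.

**Lemma 2.2.** *Let $B$ be either any solution for $K$, or a solution for a kernel satisfying (H) with $\int_0^\infty B_0\,\omega<\infty$. Then*
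$$\int_1^\infty B(t,p)\,\omega(p)\,dp\le\frac{C(\gamma,c_0)}t .$$

*Proof.* For $L\ge1$ put
$$\omega_L(p)=\omega(p)\big(1\wedge(L/p)^\mu\big),\qquad\psi(x)=1\wedge x^\gamma\wedge L^\mu x^\theta,\qquad Y(t)=\int_1^\infty B(t)\,\omega_L .$$
Then $\int_1^\infty b_p(x)\omega_L\,dp\le C\psi(x)$, so $Y\le C\langle\psi,f_t\rangle$.

For $y\le x$, integration over $[p_0,2p_0]$ with $p_0=1\vee y^{-1}$ gives $\int_1^\infty b_p(x)b_p(y)\omega_L\,dp\ge c\psi(y)$. The kernel is at least $c_0\psi(x)$. Hence, after any time at which $Y$ is finite,
$$\dot Y\le-c\langle\psi,f_t\rangle^2\le-cY^2,$$
with constants independent of $L$. If $Y$ is finite at arbitrarily small times, we obtain $Y(t)\le C/t$, and letting $L\to\infty$ proves the lemma.

In the second case of the lemma, $Y$ is finite by assumption. In the first case, for $B\neq 0$, $0<t_1<t_2$ and $p\ge1$,
$$\int_{t_1}^{t_2}A(t,p)\,dt=\log\frac{B(t_1,p)}{B(t_2,p)}\le\log\frac{p\,B(t_1,1)}{B(t_2,1)} .$$
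Integrate against $p^{-1-\mu}$ over $p\ge1$. For $x\le1$ we have $\int_1^\infty b_p(x)p^{-1-\mu}dp\ge cx^\mu$. Therefore $\int_0^1x^\theta f_t(dx)<\infty$, and so $Y(t)<\infty$, for almost every $t$. ∎

**Lemma 2.3.** *Let the kernels $K_n$ satisfy (H) with a fixed $c_0$, and let $K_n\to K$ locally uniformly on $(0,\infty)^2$. Let $B_n$ be solutions for $K_n$ with $\int B_n(0)\,\omega<\infty$. Suppose that $B_n(0)\le\bar B$ for some $\bar B\in\mathfrak B$, and that $B_n(0)\to B_0$ pointwise. Then a subsequence converges in norm, at every time, to a solution for $K$ with trace $B_0$.*

*Proof.* We have $B_n(t)\le\bar B$ and $|B_n(t,p)-B_n(t,q)|\le\bar B(|p-q|)$. By (2.2), $|\partial_tB_n|\le C(1+p)\bar B(p)$, where constants now depend on $c_0$ and $\bar B$. So a subsequence converges locally uniformly on $[0,\infty)^2$ to some $B$, with $B(t)\in\mathfrak B$. By dominated convergence it converges in norm at each time.

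Lemma 2.2 and Fatou's lemma give $\int_1^\infty B(t)\,\omega<\infty$ for $t>0$. Hence $B(t)$ has no dust.

Since $B_n\mathcal AB_n\to B\mathcal AB$, it remains to show that
$$\iint|K_n-K|\,b_p(x)b_p(y)\,f^n_t(dx)f^n_t(dy)\longrightarrow0$$
for each $t>0$, boundedly in $t$. The integrand is at most $C\phi(x)\phi(y)$, where $\phi=(1+x^\gamma)b_p$. The measures $\phi f_t^n$ have uniformly bounded total mass. They are tight at infinity by (2.1). They are tight at zero because $\phi(x)=o(x^\gamma)$ and $\langle x^\gamma,f^n_t\rangle\le C(1+1/t)$ by Lemma 2.2. Local uniform convergence of $K_n$ now gives the claim. ∎

## 3. The positivity principle

### 3.1 Bounded approximations

For $0<\varepsilon\le1$ put
$$a(x)=\frac{x^\gamma}{1+\varepsilon x^\gamma},\qquad K_\varepsilon(x,y)=a(x)+a(y).$$
These kernels satisfy (H) with $c_0=1/2$. The classical Stieltjes representation
$$\frac1{1+\varepsilon x^\gamma}=\frac1\pi\int_0^\infty\frac{\varepsilon\lambda^\gamma\sin\pi\gamma}{|1+\varepsilon\lambda^\gamma e^{i\pi\gamma}|^2}\,\frac{d\lambda}{x+\lambda}$$
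shows that there is a completely monotone function $\nu$ on $(0,\infty)$ with
$$\varepsilon\int_0^\infty e^{-qx}\nu(q)\,dq=\frac1{1+\varepsilon x^\gamma},\qquad\int_0^\infty\nu=\frac1\varepsilon,\qquad a(x)=\int_0^\infty b_q(x)\nu(q)\,dq .\tag{3.1}$$
In particular, $\nu$ is decreasing and convex. From $q^{-\gamma}\ge a(1/q)\ge\nu(q)\int_0^q(1-e^{-r/q})dr$ we get
$$\nu\le C\omega\qquad\text{uniformly in }\varepsilon.\tag{3.2}$$

Let $\mathcal M$ be the Banach space of signed measures on $(0,\infty)$ with norm $\langle1+x,|f|\rangle$. Since $K_\varepsilon$ is bounded, the coagulation operator is a bounded quadratic map on $\mathcal M$. The equation is thus an ordinary differential equation in $\mathcal M$. It preserves positivity and mass, and it decreases $\langle1,f\rangle$. Each $f\in\mathcal M_+$ therefore generates a global solution, which is $C^1$ in time and in the datum. We denote its transform by $S_t^\varepsilon B_f$.

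Define
$$DV(p)=\int_0^\infty[V(p+q)-V(p)]\,\nu(q)\,dq,\qquad\mathcal A_\varepsilon V(p)=DV(0)-DV(p).$$
For the rest of this section, $B(t)=S^\varepsilon_tB_f$ with $f\ne0$, and
$$A=\mathcal A_\varepsilon B=\langle ab_p,f_t\rangle,\qquad J=A'=\langle xa(x)e^{-px},f_t\rangle .$$
Then $\partial_tB=-BA$. Both $A$ and $B$ are bounded and Lipschitz in $p$. The function $J$ is continuous, positive and decreasing in $p$.

The linearization of $\partial_t\log B=-\mathcal A_\varepsilon B$, for a variation $w$ of $\log B$, is
$$\partial_tw=L_tw:=-\mathcal A_\varepsilon(Bw).\tag{3.3}$$
The operators $L_t$ are bounded and norm continuous in $t$ on $C_b[0,\infty)$. The same holds on the space $\mathrm{Lip}_0$ of bounded Lipschitz functions vanishing at $0$. Let $U(t,t_0)$ denote the propagator of (3.3). We will use the identities
$$L_t1=-A,\qquad L_tA=\partial_tA .\tag{3.4}$$

### 3.2 The main estimate

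For $z\ge0$ let
$$e_z(t,p)=\big(A(t,p)-A(t,z)\big)_+ .$$

**Proposition 3.1.** *For all $t,z\ge0$, the function $w(t)=U(t,0)e_z(0)$ is nonnegative and nondecreasing in $p$. For all $p>0$,*
$$p^{\gamma-1}w(t,p)\le(1-\gamma)\int_0^\infty w(t,q)\,q^{\gamma-2}dq\le\Gamma(\gamma)\,B'(0,z).\tag{3.5}$$

*Proof.* **Step 1: an identity.** We claim that
$$(L_t-\partial_t)e_z=A(t,z)\,e_z+\int_{[0,z)}(e_r-e_z)\,\kappa_{t,z}(dr),\tag{3.6}$$
where the $\kappa_{t,z}$ are nonnegative measures whose masses are bounded on bounded sets of $(t,z)$. We suppress $t$ from the notation.

Let $p\ge z$. On $[z,\infty)$ we have $e_z=A-A(z)$, and $DV(p)$ involves only the values of $V$ on $[p,\infty)$. Hence, by (3.4),
$$Le_z(p)-Le_z(z)=[LA(p)-LA(z)]-A(z)[L1(p)-L1(z)]=\partial_te_z(p)+A(z)e_z(p).$$
For $p\le z$ we have $e_z(p)=\partial_te_z(p)=0$, and
$$Le_z(p)=H(p):=\int_z^\infty[\nu(r-p)-\nu(r)]\,B(r)e_z(r)\,dr .$$
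Together these give, for all $p\ge0$,
$$(L-\partial_t)e_z(p)=A(z)e_z(p)+H(p\wedge z).$$

Since $\nu$ is decreasing and convex, $H$ is nondecreasing and convex on $[0,z]$. It vanishes at $0$, and its Lipschitz constant is at most $\varepsilon^{-1}\mathrm{Lip}(Be_z)$.

Let $H'$ denote the right derivative. Since $J$ is positive and decreasing, $H'/J$ is nonnegative, nondecreasing and right continuous on $[0,z)$. Write $H'(p)/J(p)=\kappa([0,p])$. The mass of $\kappa$ is at most $\mathrm{Lip}(H)/J(z)$, which is locally bounded in $(t,z)$. By Fubini's theorem,
$$H(p\wedge z)=\int_0^{p\wedge z}\kappa([0,q])J(q)\,dq=\int_{[0,z)}\big(A(p\wedge z)-A(r)\big)_+\,\kappa(dr).$$
The last integrand equals $e_r(p)-e_z(p)$. This proves (3.6).

**Step 2: monotonicity.** Fix $T,R>0$ and $0\le p_1<p_2$. For $t\le T$ and $z\le R$ put
$$y(t,z)=[U(T,t)e_z(t)](p_2)-[U(T,t)e_z(t)](p_1).$$
This function is continuous, and $y(T,z)\ge0$. Since $\partial_tU(T,t)=-U(T,t)L_t$, identity (3.6) gives
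$$-\partial_ty(t,z)=A(t,z)y(t,z)+\int_{[0,z)}[y(t,r)-y(t,z)]\,\kappa_{t,z}(dr).$$

Let $M$ bound both $A$ and the masses $|\kappa_{t,z}|$. Put $\tilde y=e^{-Mt}y$ and $n(t)=\max_{z\le R}\max(0,-\tilde y(t,z))$. Then
$$-\partial_t\tilde y(t,z)=\big(M+A(t,z)-|\kappa_{t,z}|\big)\tilde y(t,z)+\int\tilde y(t,r)\,\kappa_{t,z}(dr)\ge-2Mn(t).$$
Thus $n(t)\le2M\int_t^Tn$, and so $n=0$. Taking $t=0$ shows that $w(T,\cdot)$ is nondecreasing. It belongs to $\mathrm{Lip}_0$, so it is also nonnegative.

**Step 3: a decreasing integral.** Let $u(p)=p^{\gamma-1}/\Gamma(\gamma)$, whose Laplace transform is $x^{-\gamma}$. By (3.1),
$$\varepsilon^{-1}u-u*\nu=\varepsilon\nu,$$
because both sides have Laplace transform $x^{-\gamma}a(x)=(1+\varepsilon x^\gamma)^{-1}$.

The functional $I(V)=-\int_0^\infty Vu'$ is bounded on $\mathrm{Lip}_0$. If also $V'\in L^1$, then $I(V)=\int V'u$.

By Step 2, $V=Bw$ is nondecreasing and lies in $\mathrm{Lip}_0$. So $0\le V'\in L^1\cap L^\infty$, and Fubini's theorem gives
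$$\frac d{dt}I(w)=-\int(\mathcal A_\varepsilon V)'\,u=-\int V'\,(\varepsilon^{-1}u-u*\nu)=-\varepsilon\int V'\nu\le0 .$$
Since $u$ is decreasing and $a(x)\le x^\gamma$, we conclude that
$$I(w(t))\le\int_z^\infty J(0,p)u(p)\,dp\le\int_0^\infty J(0,z+p)u(p)\,dp=\langle x^{1-\gamma}a(x)e^{-zx},f\rangle\le B'(0,z).$$
This is the second inequality in (3.5). The first holds because $w$ is nonnegative and nondecreasing. ∎

Put
$$N(w)=\sup_{p>0}p^{\gamma-1}|w(p)|+\int_0^\infty|w(p)|\,p^{\gamma-2}dp .$$

**Corollary 3.2.** *Let $W\in C^2[0,\infty)$ satisfy $W(0)=0$ and $\int_0^\infty\|e_z\|_\infty|(W'/J)'(z)|\,dz<\infty$. Then, for all $t\ge0$,*
$$N\big(U(t,0)W\big)\le C\,B'(0)\frac{|W'(0)|}{J(0)}+C\int_0^\infty B'(z)\,\Big|\Big(\frac{W'}J\Big)'(z)\Big|\,dz .$$
*Here $B$, $J$ and $e_z$ are taken at time $0$, and $C$ depends only on $\gamma$.*

*Proof.* Integration by parts gives
$$W=\frac{W'(0)}{J(0)}\,e_0+\int_0^\infty\Big(\frac{W'}J\Big)'(z)\,e_z\,dz .$$
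The integral converges in $C_b$. Apply $U(t,0)$ and use (3.5). ∎

## 4. Stability, uniformly in $\varepsilon$

Corollary 3.2 will control perturbations at large $p$. For bounded $p$ we use the following lemma, which plays the role of the stability estimate in [11].

**Lemma 4.1.** *Let $B\in\mathfrak B$ be bounded. Let $V\ge0$ vanish on $(R,\infty)$, where $R\le\infty$, and suppose $\int V\omega<\infty$. Then*
$$\int_0^\infty B\,(DV)\,\omega\le C\Big(\int_0^RB\,\omega\Big)\int_0^\infty V\omega .$$

*Proof.* By Tonelli's theorem, the left side equals
$$\int_0^\infty V(r)\Big[\int_0^r\nu(r-p)B(p)\omega(p)\,dp-\varepsilon^{-1}B(r)\omega(r)\Big]dr .$$
We have $\varepsilon^{-1}B(r)\ge\int_0^r\nu(r-p)B(p)\,dp$. So by (3.2) the bracket is at most
$$C\int_0^r\omega(r-p)\,B(p)\,[\omega(p)-\omega(r)]\,dp .$$
The range $p<r/2$ contributes at most $C\omega(r)\int_0^rB\omega$. For $p>r/2$ we have $\omega(p)-\omega(r)\le C\omega(r)(r-p)/r$, so this range contributes at most $C\omega(r)B(r)r^{-\gamma}$. Finally, $B(r)r^{-\gamma}\le\int_0^rB\omega$ by concavity. ∎

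In the rest of this section, $T\ge1$, and $C_*$ denotes constants depending only on $\gamma$, $Q$ and $T$. We write $J_f(p)=\langle xa(x)e^{-px},f\rangle$.

**Lemma 4.2.** *There is $n_0=n_0(\gamma)>0$ with the following property. Let $f,g\in\mathcal M_+$ be nonzero, with $\|B_f\|,\|B_g\|\le Q$. Then for $t\le T$ and $P\ge1$,*
$$\|S^\varepsilon_tB_f-S^\varepsilon_tB_g\|\le C_*P^{n_0}\|B_f-B_g\|+C_*\sum_{R=P,2P,4P,\dots}\frac{B_{|f-g|}(R)}{R^2\,(J_f\wedge J_g)(4R)} .\tag{4.1}$$

*Proof.* For $\lambda\in[0,1]$, let $B$ be the solution for $K_\varepsilon$ with datum $(1-\lambda)f+\lambda g$. Its variation $w=\partial_\lambda\log B$ is $C^1$ in time with values in $C_b$. This follows from $B(t,p)\asymp p\wedge1$, locally uniformly in $t$, and from $b_p(x)\le(p\wedge1)(1+x)$. The variation solves (3.3), so
$$\partial_\lambda B(t)=B(t)\,U(t,0)W,\qquad W=\frac{B_g-B_f}{B(0,\cdot)} .$$
It suffices to bound $\|\partial_\lambda B(t)\|$ by the right side of (4.1).

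Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Decompose
$$W=W_{\rm low}+\sum_{R=P,2P,\dots}W_R,\qquad W_{\rm low}=\chi(p/P)\,W,\qquad W_R=\big[\chi(p/(2R))-\chi(p/R)\big]W .$$
The series converges boundedly and pointwise. By dominated convergence, $L_t$ preserves such convergence, and hence so does the Picard series for $U(t,0)$. We may therefore treat the terms separately.

*Large $p$.* The function $W_R$ is supported in $[R,4R]$. For $j\le2$ and any $\zeta\in\mathcal M$ we have $p^j|B_\zeta^{(j)}(p)|\le CB_{|\zeta|}(p)$. Also $B_{|\zeta|}(4R)\le4B_{|\zeta|}(R)$. With $B$ and $J$ taken at time $0$, this gives
$$R|W_R'|+R^2|W_R''|\le C\,\frac{B_{|f-g|}(R)}{B(R)} .$$
On $[R,4R]$ we have $B'\le B(R)/R$ and $J\ge J(4R)$. Moreover $\int_R^{4R}|(1/J)'|\le1/J(4R)$, since $J$ is decreasing. Corollary 3.2 yields
$$|U(t,0)W_R(p)|\le Cp^{1-\gamma}\,\frac{B_{|f-g|}(R)}{R^2J(4R)} .$$
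Now $J\ge J_f\wedge J_g$, and $\|p^{1-\gamma}B(t)\|\le CQ$ by (2.1). These terms therefore contribute the sum in (4.1).

*Bounded $p$.* We use a linearized form of Lushnikov's change of variables for kernels $a(x)+a(y)$ (see [16, §4.2]). Let $v$ solve
$$\partial_tv=D(Bv),\qquad v(0)=W_{\rm low}.$$
Then $v(t)$ vanishes on $[2P,\infty)$. Put $V=Bv$, and define $k_0(t),k_1(t)$ by
$$\dot k_0=-\int_0^\infty V\nu,\qquad\dot k_1=-k_0,\qquad k_0(0)=k_1(0)=0 .$$
By (3.4), the function $v+k_0+k_1A$ solves (3.3). Hence
$$B(t)\,U(t,0)W_{\rm low}=V+k_0B+k_1BA .\tag{4.2}$$

From $\partial_tV=-AV+B\,DV$ we get $\partial_t|V|\le B\,D|V|$. By Lemma 4.1, the quantity $X(t)=\int|V|\,\omega$ satisfies
$$X(t)\le X(0)\exp\Big(C\int_0^T\!\!\int_0^{2P}B(\tau,p)\,\omega(p)\,dp\,d\tau\Big).$$
The inner integral is at most $CQP$ by concavity, and at most $CQ+C/\tau$ by Lemma 2.2. Use the first bound for $\tau<1/P$ and the second for $\tau>1/P$. The exponent is then at most $C_*+C_1\log P$, where $C_1$ depends only on $\gamma$.

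Since $X(0)\le9P^2\|B_f-B_g\|$, we obtain
$$\sup_{t\le T}X(t)\le C_*P^{C_1+2}\|B_f-B_g\| .$$
By (3.2), $|k_0|$ and $|k_1|$ obey the same bound. Finally, $\|V\|\le X$, and $\|B\|+\|BA\|\le C_*$ by (2.1) and (2.2). So (4.2) contributes the first term of (4.1), with $n_0=C_1+2$. ∎

The sum in (4.1) can diverge if the data contain few small clusters. We remove this difficulty by adding a small background and then withdrawing it in dyadic steps.

**Proposition 4.3.** *There is $\eta=\eta(\gamma)>0$ such that, for all $\varepsilon\in(0,1]$, all $t\le T$, and all $f,g\in\mathcal M_+$ with $\|B_f\|,\|B_g\|\le Q$,*
$$\|S^\varepsilon_tB_f-S^\varepsilon_tB_g\|\le C_*\|B_f-B_g\|^\eta .$$

*Proof.* Write $d(f,g)$ for the left side, and put $\Delta=\|B_f-B_g\|$. Since $d\le2Q$, we may assume $0<\Delta\le1$. Choose $h\in(0,1]$ with $h\langle1,f+g\rangle\le1$, and put
$$\pi(dx)=\frac{x^{-\theta}}{x+h}\,\mathbf 1_{(0,1)}(x)\,dx,\qquad[\zeta]=\langle(x\wedge1)+h,\,|\zeta|\rangle .$$
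Then $\pi\in\mathcal M_+$, $[\pi]=1/(1-\theta)$, $\|B_\pi\|\le C$ and $[f-g]\le C_*$.

For $R\ge1$ we have
$$J_\pi(4R)\ge\frac c{R^{-1}+h}\int_0^{1/R}x^{1+\gamma-\theta}dx\ge\frac{c\,R^{\mu-2}}{R^{-1}+h},\qquad(R^{-1}+h)\,B_{|\zeta|}(R)\le[\zeta].$$
Suppose that $f_1,f_2\ge\sigma\pi$ and that their transforms have norm at most $Q+C$. Then Lemma 4.2 gives, for all $P\ge1$,
$$d(f_1,f_2)\le C_*\Big(P^{n_0}\|B_{f_1}-B_{f_2}\|+\sigma^{-1}P^{-\mu}[f_1-f_2]\Big).\tag{4.3}$$

Let $\eta_0=\mu/(n_0+\mu)$ and $0<\sigma\le1$. Taking $P=\sigma^{-1/(n_0+\mu)}$ in (4.3) gives
$$d\big(f+\sigma\pi,\ f+\tfrac\sigma2\pi\big)\le C_*(P^{n_0}\sigma+P^{-\mu})\le C_*\sigma^{\eta_0}.$$
Sum this over $\sigma,\sigma/2,\sigma/4,\dots$. For fixed $\varepsilon$ the flow is continuous on $\mathcal M_+$, so we obtain $d(f+\sigma\pi,f)\le C_*\sigma^{\eta_0}$. The same holds for $g$.

Taking $P=\Delta^{-1/(n_0+\mu)}$ in (4.3) gives $d(f+\sigma\pi,g+\sigma\pi)\le C_*\sigma^{-1}\Delta^{\eta_0}$. Altogether,
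$$d(f,g)\le C_*\big(\sigma^{\eta_0}+\sigma^{-1}\Delta^{\eta_0}\big).$$
The choice $\sigma=\Delta^{\eta_0/2}$ proves the claim with $\eta=\eta_0^2/2$. ∎

## 5. Proof of Theorem 1

We first show that every solution for $K$ is a limit of solutions for $K_\varepsilon$.

**Lemma 5.1.** *Let $B$ be a solution for $K$, and let $t_0\ge0$ be such that $M:=\int_0^\infty B(t_0)\,\omega<\infty$. Let $f^n\in\mathcal M_+$ satisfy $B_{f^n}\le B(t_0)$ and $B_{f^n}\to B(t_0)$ pointwise. Then $S^{1/n}_{t-t_0}B_{f^n}\to B(t)$ in norm for every $t\ge t_0$.*

*Proof.* Put $\varepsilon=1/n$, $B_n(t)=S^\varepsilon_{t-t_0}B_{f^n}$ and $V=B-B_n$. Then
$$\partial_tV=-V\mathcal A_\varepsilon B-B_n\mathcal A_\varepsilon V-B\,(\mathcal A-\mathcal A_\varepsilon)B .$$
We have $0\le(\mathcal A-\mathcal A_\varepsilon)B\le r_n(t):=\langle x^\gamma-a,f_t\rangle$. Also $r_n(t)\le c_\gamma M$, and $r_n(t)\to0$ for each $t>t_0$. Since $\mathcal A_\varepsilon B\ge0$,
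$$\partial_t|V|\le B_n\,D|V|+B_n\int|V|\,\nu+B\,r_n .$$
Integrate against $\omega$, using Lemma 4.1 and (3.2). The finite quantity $X=\int|V|\,\omega$ satisfies
$$X(t)\le X(t_0)+CM\int_{t_0}^t(X+r_n)\,d\tau .$$
By dominated convergence $X(t_0)\to0$. Gronwall's lemma gives $X(t)\to0$. ∎

*Proof of Theorem 1.* Traces exist by Lemma 2.1.

For existence, let $B_0=m_0p+B_{f_0}\in\mathfrak B$, and put
$$f^n=m_0\,n\,\delta_{1/n}+f_0\mathbf 1_{[1/n,n]}\in\mathcal M_+ .$$
Then $B_{f^n}\le B_0$ and $B_{f^n}\to B_0$ pointwise. Lemma 2.3, applied to $S_t^{1/n}B_{f^n}$, gives a solution with trace $B_0$.

Now let $B,\tilde B$ be any two solutions whose traces have norm at most $Q$, and let $0<t_0<t\le T$. By Lemma 2.2, Lemma 5.1 applies to both solutions at time $t_0$, with the data truncated to $[1/n,n]$. Passing to the limit in Proposition 4.3 gives
$$\|B(t)-\tilde B(t)\|\le C_*\|B(t_0)-\tilde B(t_0)\|^\eta .$$
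The constant does not depend on $t_0$. Letting $t_0\downarrow0$ and using Lemma 2.1 proves (1.2), and with it uniqueness. ∎

## 6. Self-similarity and long-time behaviour

### Proof of Theorem 2

For $c>0$, the function $cp^\rho$ belongs to $\mathfrak B$ exactly when $\gamma<\rho\le1$. With $\beta=1/(\rho-\gamma)$, the rescaling $\mathcal R_{T,T^\beta}$ preserves the trace $p^\rho$. By uniqueness it preserves the solution, so
$$S_t(p^\rho)=t^{-\rho\beta}\Phi_\rho(t^\beta p).$$
Applying $\mathcal R_{1,1/\lambda}$ gives the solutions listed in the theorem. Their traces are $\lambda^{\rho-\gamma}p^\rho$.

Conversely, let $B=t^{-\alpha}\Phi(t^\beta p)$ be a nonzero solution. Its trace satisfies $B_0(p)=T^\alpha B_0(T^{-\beta}p)$ for all $T>0$. If $\beta=0$, then $\alpha=0$ and $B$ is stationary, which contradicts $A>0$. So $\beta\ne0$, and $B_0=cp^\rho$ with $\rho=\alpha/\beta$. Since $B_0\in\mathfrak B$, we have $\rho\in(\gamma,1]$. By uniqueness, $B$ is on the list.

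Finally, (2.5) gives $\Phi_\rho(p)\sim p^\rho$ as $p\to0$. By concavity, $\langle xe^{-px},g_\rho\rangle=\Phi_\rho'(p)\sim\rho p^{\rho-1}$. Karamata's Tauberian theorem gives the stated tail. ∎

### Proof of Theorem 3(a) and Corollary 5

A function $s(t)$ as in the statement exists, because $s^\gamma B_0(1/s)$ is continuous, positive, and tends to $0$ as $s\to\infty$.

Put $B^T=\mathcal R_{T,s(T)}B$. By regular variation, $B^T(0,p)\to p^\rho$ for each $p$. Fix $\rho'\in(\gamma,\rho)$. Potter's bound [3, Thm. 1.5.6] for $p\le1$, and concavity for $p\ge1$, give
$$B^T(0,p)\le C(p^{\rho'}+p)\qquad\text{for large }T .$$
Hence $B^T(0)\to p^\rho$ in norm. Estimate (1.2) at time $1$ is the first assertion of Theorem 3(a).

If the mass $m$ is finite, then $B_0(p)\sim mp$, and we may take $s(t)=(mt)^{1/(1-\gamma)}$. By concavity, $\partial_pB^T(1,p)\to\Phi_1'(p)$ for $p>0$. These derivatives are the Laplace transforms of the probability measures in (1.3), so (1.3) follows.

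In Corollary 5, $B^T$ is a solution for the kernel $s^{-\gamma}\tilde K(sx,sy)$, where $s=s(T)$. Lemma 2.3 applies along every sequence $T\to\infty$. Every limit is a solution for $K$ with trace $p^\rho$, and so equals $S_t(p^\rho)$ by Theorem 1. Thus $B^T(1)\to\Phi_\rho$. ∎

### Proof of Theorem 3(b)

Again put $B^T=\mathcal R_{T,s(T)}B$, so that $B^T(1)\to\Phi$. For $\tau>0$ let $r_T=r_T(\tau)=s(\tau T)/s(T)$. By (2.4),
$$B^T(\tau t,p)=\tau^{-1}r_T^{-\gamma}\,B^{\tau T}(t,r_Tp),\qquad t\ge0 .\tag{6.1}$$

*The limit is self-similar.* Let $\tau\ge1$. By Theorem 1, $B^T(\tau)\to S_{\tau-1}\Phi$ in norm.

For $V\in\mathfrak B\setminus\{0\}$ write $F_V(P)=\int_0^PV\omega$. This function is continuous, strictly increasing, and zero at $P=0$. Norm convergence of $V$ implies locally uniform convergence of $F_V$. By (6.1),
$$\tau F_{B^T(\tau)}(P)=F_{B^{\tau T}(1)}(r_TP).$$
Choose $P>0$ so small that $\tau F_{S_{\tau-1}\Phi}(P)<F_\Phi(1)$. Then $r_TP<1$ for large $T$, and
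$$r_T(\tau)\longrightarrow r(\tau):=P^{-1}F_\Phi^{-1}\big(\tau F_{S_{\tau-1}\Phi}(P)\big)\in(0,\infty).$$
The same $P$ works for nearby $\tau$, so $r$ is continuous. It is multiplicative by the definition of $r_T$. Hence $r(\tau)=\tau^\beta$ for some real $\beta$. Since $r_T(\tau)=1/r_{\tau T}(1/\tau)$, we have $r_T(\tau)\to\tau^\beta$ for all $\tau>0$.

Put $B^*(\tau,p)=\tau^{-1-\gamma\beta}\Phi(\tau^\beta p)$. Passing to the limit in (6.1) gives $B^*(\tau)=S_{\tau-1}\Phi$ for $\tau\ge1$. So $B^*$ is dust-free and solves (2.3) for $\tau>1$. It is invariant under all the rescalings $\mathcal R_{T,T^\beta}$, so it is a solution for all $\tau>0$.

By Theorem 2 and its proof, $\Phi$ is a rescaling of $\Phi_\rho$, and $B^*$ has trace $cp^\rho$. Here $\rho=\gamma+1/\beta\in(\gamma,1]$, so $\beta>0$.

*The datum is regularly varying.* Fix $p>0$, and take $\tau$ so small that $\mathcal A\Phi(2\tau^\beta p)<1$. Use (6.1) with $t=0$, and apply (2.5) to $B^{\tau T}$. This gives
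$$B^*(\tau,p)\le\liminf_{T\to\infty}B^T(0,p)\le\limsup_{T\to\infty}B^T(0,p)\le\frac{B^*(\tau,p)}{1-\mathcal A\Phi(2\tau^\beta p)} .$$
Letting $\tau\to0$, we obtain
$$Ts(T)^\gamma B_0\big(p/s(T)\big)\longrightarrow cp^\rho .$$
By monotonicity, this convergence is locally uniform in $p$.

Since $s(2^{n+1})/s(2^n)\to2^\beta>1$, every large $\xi$ is within a bounded factor of some $s(2^n)$, with $n\to\infty$ as $\xi\to\infty$. Therefore $B_0(p/\xi)/B_0(1/\xi)\to p^\rho$ as $\xi\to\infty$. ∎

### Proof of Theorem 4

Constants may now depend on $f_0$. For $k\ge0$ let
$$B^{[k]}(t,p)=2^kB\big(2^{k(1-\gamma)}t,\,2^{-k}p\big).$$
These are solutions, by (2.4). The initial measures $f_0$ and $\tilde f_0$ of $B^{[0]}$ and $B^{[1]}$ have mass one and finite third moments. Both are supported in some $[x_1,\infty)$ with $x_1>0$.

*Upper bound.* Linearize the flow for $K_\varepsilon$ along the segment $f^\lambda=(1-\lambda)f_0+\lambda\tilde f_0$, as in Lemma 4.2. The initial variation is $W=(B_{\tilde f_0}-B_{f_0})/B_{f^\lambda}$.

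The third moments are finite, so $W\in C^2[0,\infty)$. The masses agree, so $W(0)=0$. Uniformly in $\lambda$ and $\varepsilon$, at time $0$ we have
$$|W'|+|W''|\le Ce^{-x_1p},\qquad\frac{B_{f^\lambda}'}{J}\le\frac1{a(x_1)}\le C,\qquad\frac{|J'|}J\le\frac{|J'(0)|}{J(0)}\le C,\qquad\|e_z\|_\infty\le CB_{f^\lambda}'(z).$$
The third bound uses the log-convexity of the Laplace transform $J$. The others use the condition on the support.

Corollary 3.2 now gives $N(U(t,0)W)\le C$ for all $t$. Integrate in $\lambda$, and let $\varepsilon\to0$ using Lemma 5.1 with $t_0=0$. Since $N$ is lower semicontinuous under pointwise convergence,
$$N\big(\log(B^{[1]}(t)/B^{[0]}(t))\big)\le C\qquad\text{for all }t\ge0 .$$

We have $N(w(\cdot/s))=s^{\gamma-1}N(w)$. Therefore
$$N\big(\log(B^{[k+1]}(t)/B^{[k]}(t))\big)\le C\,2^{-k(1-\gamma)} .$$
The traces $B^{[k]}(0,p)$ increase to $p$. By Theorem 1, $B^{[k]}(t)\to B^*(t):=S_t(p)$. Summing over $k$ gives $N\big(\log(B(t)/B^*(t))\big)\le C$.

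Finally, $\mathcal E(t,p)=\log(B/B^*)(t,p/s)$ and $s^{\gamma-1}=1/t$. Hence $N(\mathcal E(t))\le C/t$, which contains both upper bounds.

*Lower bound.* Every solution of mass one satisfies, for $t>0$,
$$\int_0^\infty A(t,p)\,p^{\gamma-2}dp=\frac{\Gamma(\gamma)}{1-\gamma}\langle x,f_t\rangle=\frac{\Gamma(\gamma)}{1-\gamma}.$$
Apply this to $B$ and to $B^*$, and use $\partial_t\log B=-A$. We obtain the conservation law
$$\int_0^\infty\log\frac{B^*(t,p)}{B(t,p)}\,p^{\gamma-2}dp=\int_0^\infty\log\frac p{B_0(p)}\,p^{\gamma-2}dp=:c>0 .$$
After rescaling, this reads $\int_0^\infty\mathcal E(t,q)\,q^{\gamma-2}dq=-c/t$, which gives the lower bound. ∎

## References

1. D. Aldous, *Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists*, Bernoulli 5 (1999).
2. J. Bertoin, *Eternal solutions to Smoluchowski's coagulation equation with additive kernel and their probabilistic interpretations*, Ann. Appl. Probab. 12 (2002).
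3. N. H. Bingham, C. M. Goldie, J. L. Teugels, *Regular Variation*, Cambridge University Press, 1987.
4. J. A. Cañizo, S. Mischler, *Regularity, local behavior and partial uniqueness for self-similar profiles of Smoluchowski's coagulation equation*, Rev. Mat. Iberoam. 27 (2011).
5. J. A. Cañizo, S. Throm, *The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel*, J. Differential Equations 270 (2021); arXiv:1910.08015.
6. P. G. J. van Dongen, M. H. Ernst, *Scaling solutions of Smoluchowski's coagulation equation*, J. Stat. Phys. 50 (1988).
7. M. Escobedo, S. Mischler, *Dust and self-similarity for the Smoluchowski coagulation equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 23 (2006).
8. M. Escobedo, S. Mischler, M. Rodriguez Ricard, *On self-similarity and stationary problem for fragmentation and coagulation models*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).
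9. N. Fournier, Ph. Laurençot, *Existence of self-similar solutions to Smoluchowski's coagulation equation*, Comm. Math. Phys. 256 (2005).
10. N. Fournier, Ph. Laurençot, *Local properties of self-similar solutions to Smoluchowski's coagulation equation with sum kernels*, Proc. Roy. Soc. Edinburgh Sect. A 136 (2006).
11. N. Fournier, Ph. Laurençot, *Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels*, J. Funct. Anal. 233 (2006).
12. E. Franco, B. Kepka, *Long-time behaviour of rouleau formation models*, arXiv:2603.28194 (2026).
13. S. Kamenomostskaya (Kamin), *The asymptotic behaviour of the solution of the filtration equation*, Israel J. Math. 14 (1973).
14. Ph. Laurençot, *Uniqueness of mass-conserving self-similar solutions to Smoluchowski's coagulation equation with inverse power law kernels*, J. Stat. Phys. 171 (2018).
15. Ph. Laurençot, B. Niethammer, J. J. L. Velázquez, *Oscillatory dynamics in Smoluchowski's coagulation equation with diagonal kernel*, Kinet. Relat. Models 11 (2018).
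16. F. Leyvraz, *Scaling theory and exactly solved models in the kinetics of irreversible aggregation*, Phys. Rep. 383 (2003).
17. F. Leyvraz, *Exact asymptotic solution of an aggregation model with a bell-shaped distribution*, arXiv:2010.04843.
18. G. Menon, R. L. Pego, *Approach to self-similarity in Smoluchowski's coagulation equations*, Comm. Pure Appl. Math. 57 (2004).
19. G. Menon, R. L. Pego, *The scaling attractor and ultimate dynamics for Smoluchowski's coagulation equations*, J. Nonlinear Sci. 18 (2008).
20. B. Niethammer, S. Throm, J. J. L. Velázquez, *A revised proof of uniqueness of self-similar profiles to Smoluchowski's coagulation equation for kernels close to constant*, arXiv:1510.03361.
21. B. Niethammer, J. J. L. Velázquez, *Self-similar solutions with fat tails for Smoluchowski's coagulation equation with locally bounded kernels*, Comm. Math. Phys. 318 (2013); arXiv:1111.6379.
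22. R. L. Schilling, R. Song, Z. Vondraček, *Bernstein Functions: Theory and Applications*, 2nd ed., De Gruyter, 2012.
23. S. Throm, *Uniqueness of fat-tailed self-similar profiles to Smoluchowski's coagulation equation for a perturbation of the constant kernel*, arXiv:1704.01949.
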